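\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rmax}{rmax}

\begin{document}

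\title{From exceptional divisors to obstructions for complete Calabi--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complement of a divisor in a projective manifold carries a K\"ahler metric of infinite volume if and only if the divisor has positive numerical dimension. The same invariant decides whether closed positive $(1,1)$-currents and analytic hypersurfaces extend across the divisor. We deduce a numerical obstruction to complete K\"ahler metrics of non-negative Ricci curvature. In particular, in every dimension at least three there are smooth connected anticanonical divisors whose complement is simply connected and has no complete Calabi--Yau metric, as predicted by Guenancia.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By Yau's solution of the Calabi conjecture \cite{Yau78}, every compact K\"ahler manifold with trivial canonical bundle has a Ricci-flat K\"ahler metric. The corresponding problem for open manifolds goes back to \cite{Yau80}: given a projective manifold $X$ and a divisor $D$, typically anticanonical, when does $X\setminus D$ carry a \emph{complete} Ricci-flat K\"ahler metric?

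In this paper, we show that such a metric forces $D$ to move numerically. The obstruction comes from a question about volume, which we answer completely. A complete non-compact manifold of non-negative Ricci curvature has infinite volume, and we determine exactly which smooth quasi-projective varieties admit a K\"ahler metric of infinite volume.

Complete Ricci-flat K\"ahler metrics were constructed by Tian and Yau \cite{TY90} when $D$ is smooth and ample, by Hein \cite{Hein} when $D$ is a fibre of a rational elliptic surface, by Haskins, Hein and Nordstr\"om \cite{HHN} when $D$ is smooth with trivial normal bundle, and by Collins and Li \cite{CL} for certain divisors with two ample components. In all these cases $D$ is nef. In the other direction, Guenancia \cite[Proposition 3.4]{Gue} recently gave a pair with no such metric. There $D$ is disconnected and the argument is the Cheeger--Gromoll splitting theorem, which does not apply when there is only one end. He also wrote down a pair with $D$ smooth and connected and suggested that it has no such metric either \cite[Remark 3.5]{Gue}.

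Our approach belongs to the theory of removable singularities. Analytic hypersurfaces extend across analytic sets of codimension at least two by the theorem of Remmert and Stein \cite{RS}, and Harvey \cite{Harvey} proved the same for closed positive $(1,1)$-currents. One therefore expects extension across divisors which can be contracted, such as the negative definite curves of Grauert \cite{Gra62}. We show that no contraction is needed, and that extension is governed by a purely numerical condition.

\subsection{Results}

Throughout, $X$ is a connected complex projective manifold of dimension $n\geq 2$, $D\subset X$ is a non-zero reduced divisor with arbitrary singularities, and $U=X\setminus D$. We call $D$ \emph{exceptional} if it supports no non-zero effective $\RR$-divisor with movable class. Equivalently, $D$ has numerical dimension zero (see Section \ref{sec:exceptional}). We prove two main theorems.

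\begin{maintheorem}\label{thm:A}
The following are equivalent.
\begin{enumerate}[(i)]
\item The divisor $D$ is exceptional.
\item Every closed positive $(1,1)$-current on $U$ has finite mass with respect to a K\"ahler form on $X$, and so extends to a closed positive current on $X$.
\item Every K\"ahler metric on $U$ has finite volume.
\item Every complete K\"ahler metric on $U$ has finite volume.
\item Every closed analytic hypersurface of $U$ is algebraic.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{thm:B}
Suppose that $U$ carries a complete K\"ahler metric of non-negative Ricci curvature. Then $D$ supports a non-zero effective $\RR$-divisor with movable class. If $D$ is irreducible, then the class of $D$ is movable and the normal bundle $\cO_X(D)|_D$ is pseudoeffective.
\end{maintheorem}

No assumption is made on the cohomology class of the metric, on its volume form or on its behaviour at infinity. Theorem \ref{thm:B} confirms Guenancia's prediction (see Theorem \ref{thm:negative}), and it applies to anticanonical divisors which cannot be contracted (see Theorem \ref{thm:wehler}). Together with \cite{TY90,HHN}, it solves the existence problem for smooth anticanonical divisors with Picard group $\ZZ$ (see Corollary \ref{cor:picard}).

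\subsection{Future directions}
Theorem \ref{thm:A} shows that Theorem \ref{thm:B} is everything that infinite volume can tell us. We do not claim that its conclusion is sufficient for a complete Ricci-flat K\"ahler metric to exist. For instance, our argument does not decide what happens for a smooth anticanonical divisor which is movable but not nef. It would also be interesting to prove the equivalence of (i)--(iv) for compact K\"ahler manifolds. Our analytic estimate works in that setting, but the construction of the model on which we apply it uses the differentiability of the volume function on projective manifolds.

\subsection{Organisation}
Section \ref{sec:background} collects what we need about exceptional divisors, volumes and currents. Section \ref{sec:extension} proves Theorems \ref{thm:A} and \ref{thm:B}: we build a birational model on which the boundary is negative against one positive form, and then bound the mass of a current on this model. Section \ref{sec:examples} applies the results to anticanonical divisors.

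\section{Background}\label{sec:background}

In this section, we fix notation and state the results from the literature on which the proofs rest. We start with the algebraic ones and then turn to currents.

\subsection{Exceptional divisors}\label{sec:exceptional}

A class in $N^1(X)_\RR$ is \emph{movable} if it lies in the closed cone generated by the divisors whose complete linear system has base locus of codimension at least two. The following notion is due to Boucksom \cite{Bou}.

\begin{definition}
The divisor $D=\sum D_i$ is \emph{exceptional} if no non-zero divisor $\sum a_iD_i$ with real coefficients $a_i\geq 0$ has movable class.
\end{definition}

We use the divisorial Zariski decomposition of Nakayama \cite[Chapter III]{Nak} and Boucksom \cite{Bou}. For an ample divisor $A$ and a prime divisor $F$, let $\sigma_F(D)$ be the limit, as $k\to\infty$, of the asymptotic order of vanishing of $D+A/k$ along $F$. Set $N_\sigma(D)=\sum_F\sigma_F(D)F$. Then $0\leq N_\sigma(D)\leq D$, and $D-N_\sigma(D)$ has movable class.

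\begin{lemma}\label{lem:base}
Let $D$ be exceptional and $A$ ample. For $k\gg0$, every section of every positive multiple of $A+kD$ vanishes on $D$.
\end{lemma}

\begin{proof}
The divisor $D-N_\sigma(D)$ is effective, supported on $D$ and movable, so it is zero. Hence for $k\gg 0$ the asymptotic order of vanishing of $D+A/k$ along each $D_i$ is positive.
\end{proof}

Conversely, $N_\sigma(D)=D$ implies that $D$ is exceptional \cite[Section 3]{Bou}. By \cite[Section V.1]{Nak}, the equality $N_\sigma(D)=D$ holds if and only if $h^0(X,A+kD)$ is bounded as $k\to\infty$ for every ample $A$. This is what is meant by \emph{numerical dimension zero}.

\begin{example}
The numerical dimension cannot be replaced by the Iitaka dimension in our results. In Serre's example \cite[Section VI.3]{Hart}, $D$ is a section of a ruled surface over an elliptic curve with $D^2=0$, and no multiple of $D$ moves. Its complement is biholomorphic to $(\CC^*)^2$ and so has a complete flat K\"ahler metric. Here $D$ is nef, hence not exceptional.
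\end{example}

\subsection{Volumes and multiplier ideals}

Let $L$ be a big divisor and $F$ a prime divisor on $X$. Write $H^0(X|F,pL)$ for the image of $H^0(X,pL)\to H^0(F,pL)$. The \emph{restricted volume} is
\[
\vol_{X|F}(L)=\limsup_{p\to\infty}\frac{\dim H^0(X|F,pL)}{p^{n-1}/(n-1)!}.
\]
It is homogeneous of degree $n-1$ in $L$ \cite[Section 2]{ELMNP}, so it is defined for big $\QQ$-divisors. The next theorem is due to Boucksom, Favre and Jonsson \cite[Theorems A and B]{BFJ09} in parts (1) and (2), and to Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa \cite[Theorems 2.13 and 5.7]{ELMNP} in part (3).

\begin{theorem}\label{thm:volume}
\begin{enumerate}
\item The function $\vol$ is $C^1$ on the big cone of $N^1(X)_\RR$. Its derivative at $L$ in the direction $F$ is written $n\langle L^{n-1}\rangle\cdot F$. By homogeneity, $\langle L^{n-1}\rangle\cdot L=\vol(L)$.
\item If $L$ is a big $\QQ$-divisor and $F$ is prime, then $\langle L^{n-1}\rangle\cdot F=\vol_{X|F}(L)$.
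\item Suppose moreover that $\vol_{X|F}(L)>0$. Let $M_p$ be the moving part of $|pL|$ on a resolution of its base ideal, and let $F_p$ be the strict transform of $F$. Then $(M_p/p)^{n-1}\cdot F_p$ tends to $\vol_{X|F}(L)$ as $p$ becomes sufficiently large and divisible.
\end{enumerate}
\end{theorem}

We also need the asymptotic multiplier ideals $\cJ_m=\cJ(\|mL\|)$; see \cite{DEL} and \cite[Sections 11.1 and 11.2]{Laz}.

\begin{theorem}\label{thm:multiplier}
Let $L$ be a big divisor and $A$ a very ample divisor.
\begin{enumerate}
\item For all $l,m\geq1$, the base ideal of $|lmL|$ is contained in $\cJ_m^{\,l}$.
\item There is $m_0>0$ such that $\cO_X(mL+m_0A)\otimes\cJ_m$ is globally generated for all $m\geq1$.
\end{enumerate}
\end{theorem}

\subsection{Currents}

Our reference is \cite[Chapters I and III]{Dem}. We normalise $d^c$ so that $dd^c=\frac{i}{2\pi}\partial\bar\partial$. If $s$ is a section of a Hermitian line bundle with curvature form $\theta$, then $dd^c\log|s|^2=[s=0]-\theta$. Given a K\"ahler form $\omega$ on $X$, the \emph{mass} of a positive $(1,1)$-current $T$ on $U$ is $\int_UT\wedge\omega^{n-1}$. By the Skoda--El Mir theorem, if $T$ is closed and has finite mass, then its extension by zero is closed on $X$.

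We write $\rmax(u,v)$ for a regularised maximum. It is smooth, convex and non-decreasing in both variables, commutes with adding the same number to both variables, and equals $\max(u,v)$ when $|u-v|\geq1$. For smooth functions $u,v$, convexity gives
\begin{equation}\label{eq:rmax}
dd^c\rmax(u,v)\geq\lambda\,dd^cu+(1-\lambda)\,dd^cv,
\end{equation}
where $\lambda\in[0,1]$ is the partial derivative of $\rmax$ in its first variable.

\section{Extension across the boundary}\label{sec:extension}

\subsection{A model with negative boundary}

On a surface, an exceptional curve has negative definite intersection matrix. Our first goal is a substitute for this fact in higher dimension. It holds after blowing up, and the intersection numbers must be taken against a suitable form.

\begin{definition}\label{def:negative}
Let $E=\sum E_j$ be a simple normal crossings divisor on a projective manifold $Y$ of dimension $n$. We say that $E$ is \emph{negative} if there are a K\"ahler form $\omega$, a smooth closed $(n-2,n-2)$-form $\Gamma$ with $\Gamma-\omega^{n-2}$ strongly positive, and a divisor $Z=\sum a_jE_j$ with all $a_j>0$, such that
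\[
Z\cdot E_j\cdot[\Gamma]<0\quad\text{for all }j.
\]
\end{definition}

\begin{proposition}\label{prop:model}
If $D$ is exceptional, there is a birational morphism $\pi\colon Y\to X$ from a projective manifold such that $E=\pi^{-1}(D)$ is a negative simple normal crossings divisor.
\end{proposition}

We will find a semiample class $H$ and an ample class $H'$ such that $H-H'$ is effective, and yet $H'$ has larger volume than $H$ on every boundary component. The class $H$ comes from the proof of Fujita's approximation theorem by Demailly, Ein and Lazarsfeld \cite{DEL}. The class $H'$ comes from maximising a volume functional, as in the variational method for the Minkowski problem and for non-archimedean Monge--Amp\`ere equations \cite{BFJ15}.

\subsubsection{The first modification}
Assume that $D$ is exceptional. Fix a very ample divisor $A$ and let $L_0=A+kD$ with $k$ as in Lemma \ref{lem:base}. Put $V=\vol(L_0)>0$ and $\gamma=\langle L_0^{n-1}\rangle$. The restricted volume of $L_0$ on each $D_i$ is zero, so Theorem \ref{thm:volume} gives
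\begin{equation}\label{eq:gamma}
\gamma\cdot D_i=0\ \text{ for all }i,\qquad\gamma\cdot A=\gamma\cdot L_0=V.
\end{equation}
Take $\cJ_m$ and $m_0$ as in Theorem \ref{thm:multiplier} for $L_0$. By continuity of the volume, we may fix $m$ so large that $\varepsilon=m_0/m$ satisfies
\begin{equation}\label{eq:epsilon}
n\big(\vol(L_0+\varepsilon A)-V\big)<V.
\end{equation}
The system $|mL_0|$ has no base points on $U$, so $\cJ_m$ is trivial on $U$. Choose a log resolution $\mu\colon X_1\to X$ of $\cJ_m$ and $D$ which is an isomorphism over $U$. Write $B=\sum B_j$ for the reduced divisor $\mu^{-1}(D)$, and $\cJ_m\cdot\cO_{X_1}=\cO_{X_1}(-G)$. Then $G$ is effective and supported on $B$, and the $\QQ$-divisor
\[
H=\mu^*(L_0+\varepsilon A)-G/m
\]
is semiample.

\begin{lemma}\label{lem:H}
We have $V\leq H^n\leq\vol(L_0+\varepsilon A)$. For every prime divisor $F_1\subset X_1$ not contained in $B$, we have $H^{n-1}\cdot F_1\geq\gamma\cdot\mu_*F_1$.
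\end{lemma}

\begin{proof}
The upper bound holds because $H^n=\vol(H)$ and $G$ is effective. Let $F=\mu(F_1)$, which is a prime divisor, and choose a section $s$ of $A$ which does not vanish identically on $F$. By Theorem \ref{thm:multiplier}(1), the pullback of any section of $lmL_0$ vanishes along $lG$. Dividing by the equation of $lG$ and multiplying by $\mu^*s^{lm_0}$ defines injections
\[
H^0(X,lmL_0)\hookrightarrow H^0(X_1,lmH),\qquad H^0(X|F,lmL_0)\hookrightarrow H^0(F_1,lmH).
\]
Let $l\to\infty$. As $H$ is nef, we obtain $V\leq H^n$ and $\vol_{X|F}(L_0)\leq H^{n-1}\cdot F_1$. Theorem \ref{thm:volume}(2) finishes the proof.
\end{proof}

The point of this lemma is that a single $H$ works for all $F_1$. We use it to control the set
\[
P=\Big\{Z=\sum z_jB_j\ :\ z_j\geq0\text{ and }H-Z\text{ is pseudoeffective}\Big\}.
\]
This set is closed, and intersecting with a power of an ample class shows that it is bounded.

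\begin{lemma}\label{lem:barrier}
Every $Z\in P$ satisfies $H^{n-1}\cdot Z\leq H^n-V$.
\end{lemma}

\begin{proof}
For $0<t<1$, the class $H-tZ=(1-t)H+t(H-Z)$ is big. Hence $H-tZ\equiv Z'+F_1$, where $Z'$ and $F_1$ are effective $\RR$-divisors, $Z'$ is supported on $B$, and $F_1$ has no component in $B$. The class of $\mu_*F_1$ differs from $(1+\varepsilon)A$ by a combination of the $D_i$. So $\gamma\cdot\mu_*F_1=(1+\varepsilon)V$ by \eqref{eq:gamma}. Since $H$ is nef, Lemma \ref{lem:H} gives
\[
t\,H^{n-1}\cdot Z\leq H^n-H^{n-1}\cdot F_1\leq H^n-V.
\]
Now let $t\to1$.
\end{proof}

\begin{lemma}\label{lem:L}
There is an effective $\QQ$-divisor $Z_0$ supported on $B$ such that $L=H-Z_0$ is big and
\[
\vol_{X_1|B_j}(L)>H^{n-1}\cdot B_j\quad\text{for all }j.
\]
\end{lemma}

\begin{proof}
For $\eta>0$, consider the continuous function
\[
\Phi(Z)=\vol(H-Z)+n\,H^{n-1}\cdot Z+\eta\sum_jz_j
\]
on the compact set $P$. We have $\Phi(0)=H^n\geq V$. If $H-Z$ is not big, its volume is zero, and Lemma \ref{lem:barrier} gives $\Phi(Z)\leq n(H^n-V)+\eta\sum z_j$. By \eqref{eq:epsilon} and Lemma \ref{lem:H}, we can fix $\eta$ so small that this bound is less than $V$ on all of $P$.

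Thus $\Phi$ attains its maximum at a point $Z_0$ for which $L=H-Z_0$ is big. For small $t>0$ we have $Z_0+tB_j\in P$, so the derivative of $\Phi$ in the direction $B_j$ is non-positive:
\[
-n\langle L^{n-1}\rangle\cdot B_j+n\,H^{n-1}\cdot B_j+\eta\leq0.
\]
Hence $\langle L^{n-1}\rangle\cdot B_j>H^{n-1}\cdot B_j$ for all $j$. As the volume is $C^1$ on the big cone, these inequalities persist when $Z_0$ is replaced by a nearby effective $\QQ$-divisor supported on $B$. We conclude by Theorem \ref{thm:volume}(2).
\end{proof}

\subsubsection{The second modification}

\begin{proof}[Proof of Proposition \ref{prop:model}]
The restricted volumes in Lemma \ref{lem:L} are positive, since $H$ is nef. Take $p$ sufficiently large and divisible, and let $\nu\colon Y\to X_1$ be a log resolution of $B$ and of the base ideal of $|pL|$. Set $\pi=\mu\circ\nu$ and $E=\pi^{-1}(D)$. Let $M$ be $1/p$ times the moving part of $\nu^*|pL|$. Then $M$ is nef and big, and by Theorem \ref{thm:volume}(3) the strict transforms $B_j'$ satisfy
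\[
M^{n-1}\cdot B_j'>(\nu^*H)^{n-1}\cdot B_j'.
\]
By Kodaira's lemma there is an effective divisor $N$ such that $H'=M-tN$ is ample for all small rational $t>0$. Fix $t$ small enough that these inequalities still hold with $H'$ in place of $M$. Any other component $E_j$ of $E$ is contracted by $\nu$, so $(\nu^*H)^{n-1}\cdot E_j=0$. Therefore
\begin{equation}\label{eq:compare}
H'^{\,n-1}\cdot E_j>(\nu^*H)^{n-1}\cdot E_j\quad\text{for every component }E_j\text{ of }E.
\end{equation}

By construction, $\nu^*H-H'$ is numerically equivalent to an effective $\QQ$-divisor. Write this divisor as $Z+R$, where $Z$ is supported on $E$ and $R$ has no component in $E$. Choose a K\"ahler form $\omega$ in the class $H'$ and a smooth closed semipositive form $\beta$ in the semiample class $\nu^*H$. Put
\[
\Gamma=\sum_{i=0}^{n-2}\beta^i\wedge\omega^{n-2-i}.
\]
Then $\Gamma-\omega^{n-2}$ is strongly positive and $(\beta-\omega)\wedge\Gamma=\beta^{n-1}-\omega^{n-1}$. The divisors $R$ and $E_j$ meet properly, so $R\cdot E_j\cdot[\Gamma]\geq0$. By \eqref{eq:compare},
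\[
Z\cdot E_j\cdot[\Gamma]\leq\big((\nu^*H)^{n-1}-H'^{\,n-1}\big)\cdot E_j<0.
\]
Adding a small multiple of $E$ to $Z$ makes all its coefficients positive and preserves these inequalities.
\end{proof}

\subsection{The mass estimate}

We now show that a negative boundary is removable. The estimate is an integration by parts of the kind used in Sibony's work on extension of currents \cite{Sib}. It does not require the current to have a global potential.

\begin{proposition}\label{prop:mass}
If $E\subset Y$ is negative, every closed positive $(1,1)$-current on $Y\setminus E$ has finite mass.
\end{proposition}

Keep the notation of Definition \ref{def:negative}. Below, $c$ and $C$ denote positive constants which may change from line to line. Let $s_j$ be the section defining $E_j$, choose a Hermitian metric on $\cO_Y(E_j)$ with curvature form $\theta_j$, and put $\theta=\sum a_j\theta_j$.

To a real $(1,1)$-form $\alpha$ we attach the Hermitian form $q_\alpha$ on $(1,0)$-covectors given by
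\[
\alpha\wedge\Gamma\wedge i\xi\wedge\bar\xi=q_\alpha(\xi)\,\omega^n.
\]
The assumption on $\Gamma$ implies that $q_\alpha\geq0$ when $\alpha\geq0$, and that
\begin{equation}\label{eq:wedge}
q_{i\zeta\wedge\bar\zeta}(\xi)\geq c\,|\zeta\wedge\xi|^2.
\end{equation}
For $x\in E$, let $N_x^*$ be the span of the conormal lines of the components through $x$.

\begin{lemma}\label{lem:psi}
There is a smooth function $\psi$ on $Y$ such that, for $\alpha=-\theta+dd^c\psi$, the form $q_\alpha$ is positive definite on $N_x^*$ for every $x\in E$.
\end{lemma}

\begin{proof}
We first treat the singular locus $S$ of $E$, which may be empty. For $\delta>0$ let $\psi_0=\sum_j\log(|s_j|^2+\delta)$. With $\nabla$ the Chern connection, we have
\[
dd^c\log(|s_j|^2+\delta)=\frac{\delta}{(|s_j|^2+\delta)^2}\,\frac{i}{2\pi}\nabla s_j\wedge\overline{\nabla s_j}-\frac{|s_j|^2}{|s_j|^2+\delta}\,\theta_j.
\]
Along each compact set $E_i\cap E_j$ with $i\neq j$, the covectors $\nabla s_i$ and $\nabla s_j$ are independent. So \eqref{eq:wedge} gives $q_{-\theta+dd^c\psi_0}(\xi)\geq(c/\delta-C)|\xi|^2$ on $S$, with constants independent of $\delta$. Fix $\delta$ small. Then $q_{-\theta+dd^c\psi_0}$ is positive definite on an open neighbourhood $W$ of $S$.

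At a point of $E_j\setminus S$, the required condition says that the top degree form $(\alpha\wedge\Gamma)|_{E_j}$ is positive. The operator $u\mapsto dd^cu\wedge\Gamma$ on the compact connected manifold $E_j$ is elliptic and its kernel consists of the constants. It is self-adjoint because $\Gamma$ is closed. As $\int_{E_j}\theta\wedge\Gamma<0$, there are therefore a smooth function $u_j$ on $E_j$ and a constant $c_j>0$ with
\[
(-\theta+dd^cu_j)\wedge\Gamma=c_j\,\omega^{n-1}\quad\text{on }E_j.
\]
For small $t>0$, the function $v_j=u_j+t\sum_{i\neq j}\log|s_i|^2$ satisfies $(-\theta+dd^cv_j)\wedge\Gamma>0$ on $E_j\setminus S$, and it tends to $-\infty$ along $E_j\cap S$.

Subtract a constant from $\psi_0$ so that $\psi_0<v_j-1$ on the compact set $E_j\setminus W$ for all $j$. Then $\psi_j=\rmax(v_j,\psi_0)$ is a smooth function on $E_j$, equal to $\psi_0$ near $E_j\cap S$ and to $v_j$ near $E_j\setminus W$. By \eqref{eq:rmax}, it satisfies $(-\theta+dd^c\psi_j)\wedge\Gamma>0$ on all of $E_j$. The difference $\psi_j-\psi_0$ has compact support in $E_j\setminus S$. Extend it to a smooth function $f_j$ on $Y$ whose support misses the other components of $E$. Then $\psi=\psi_0+\sum f_j$ has the required property.
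\end{proof}

On $Y\setminus E$ define
\[
\tau=-\sum_ja_j\log|s_j|^2-\psi.
\]
This function has compact sublevel sets and satisfies $dd^c\tau=-\alpha$. Put $a=\sum a_j$.

\begin{lemma}\label{lem:pointwise}
There are $\tau_0$ and $c>0$ such that
\[
\big(\alpha+e^{-\tau/2a}\,d\tau\wedge d^c\tau\big)\wedge\Gamma\geq c\,\omega^{n-1}\quad\text{on }\{\tau\geq\tau_0\}.
\]
\end{lemma}

\begin{proof}
Near $x\in E$, take coordinates in which the components through $x$ are given by $z_j=0$. Then $\partial\tau=-\sum a_j\,dz_j/z_j+O(1)$, the sum being over these components. This has two consequences.

First, put $\rho=\min_j|s_j|$. Near $E$ we have $|\partial\tau|\geq c/\rho$ and $\tau\leq-a\log\rho^2+C$. Hence $|\partial\tau|^2\geq ce^{\tau/a}$, and $e^{-\tau/2a}|\partial\tau|^2$ tends to infinity with $\tau$.

Secondly, every limit at $x$ of the unit covector $\zeta=\partial\tau/|\partial\tau|$ lies in $N_x^*$. By Lemma \ref{lem:psi} and compactness, $q_\alpha(\zeta)\geq c$ when $\tau$ is large.

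Write an arbitrary covector as $\xi=\lambda\zeta+\xi'$ with $\xi'$ orthogonal to $\zeta$. By \eqref{eq:wedge}, for $K>0$ we have
\[
q_{\alpha+Ki\zeta\wedge\bar\zeta}(\xi)\geq c|\lambda|^2-C|\lambda||\xi'|+(cK-C)|\xi'|^2.
\]
The right hand side is at least $\frac c2|\xi|^2$ once $K$ exceeds a fixed constant. We apply this with $K=e^{-\tau/2a}|\partial\tau|^2/2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mass}]
Let $T$ be a closed positive $(1,1)$-current on $Y\setminus E$. The function $g(t)=\exp(2ae^{-t/2a})$ satisfies $g\geq1$ and $g'=-e^{-t/2a}g$. Let $\chi$ be a smooth non-increasing function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $r>\tau_0+1$ put
\[
h_r(t)=\big(1-\chi(t-\tau_0)\big)\,\chi(t-r)\,g(t).
\]
The form $h_r(\tau)\,d^c\tau\wedge\Gamma$ is smooth with compact support in $Y\setminus E$. Since $T$ and $\Gamma$ are closed,
\[
\int_{Y\setminus E}T\wedge\big(h_r(\tau)\,\alpha-h_r'(\tau)\,d\tau\wedge d^c\tau\big)\wedge\Gamma=0.
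\]
The contribution of the compact set $\{\tau\leq\tau_0+1\}$ is a finite number $-I$ which does not depend on $r$. For $t>\tau_0+1$ we have $-h_r'(t)\geq e^{-t/2a}h_r(t)$. By Lemma \ref{lem:pointwise}, the integrand on $\{\tau>\tau_0+1\}$ is therefore at least $c\,h_r(\tau)\,T\wedge\omega^{n-1}$. As $h_r\geq1$ on $[\tau_0+1,r]$, we find
\[
c\int_{\{\tau_0+1<\tau\leq r\}}T\wedge\omega^{n-1}\leq I.
\]
Letting $r\to\infty$ shows that $T$ has finite mass.
\end{proof}

\subsection{The main theorems}

It remains to put the two propositions together and to prove the converse statements. In this section $\omega$ is a K\"ahler form on $X$ in the class of an ample divisor $A$.

\begin{lemma}\label{lem:finite}
A K\"ahler form $\omega_U$ on $U$ of finite mass has finite volume.
\end{lemma}

\begin{proof}
This is the standard bound for non-pluripolar Monge--Amp\`ere masses. The extension of $\omega_U$ by zero is closed and positive. Write it as $\theta+dd^c\varphi$, with $\theta$ smooth on $X$ and $\varphi$ quasi-plurisubharmonic on $X$ and smooth on $U$. Choose $C>0$ with $\theta\leq C\omega$. The function $\varphi_k=\max(\varphi,-k)$ is bounded and $C\omega$-plurisubharmonic, and it agrees with $\varphi$ on the open set $U\cap\{\varphi>-k\}$. Using Bedford--Taylor products,
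\[
\int_{U\cap\{\varphi>-k\}}\omega_U^n\leq\int_X(C\omega+dd^c\varphi_k)^n=C^n\int_X\omega^n.
\]
Now let $k\to\infty$.
\end{proof}

\begin{proposition}\label{prop:infinite}
If $D$ is not exceptional, then $U$ has a complete K\"ahler metric of infinite volume.
\end{proposition}

\begin{proof}
Let $Z=\sum a_iD_i$ be non-zero and effective with movable class. Put $\ell=\sum a_i\log|s_i|^2$, where $s_i$ defines $D_i$, so that $\theta+dd^c\ell=[Z]$ for a smooth form $\theta$.

For each $j\geq1$, the class $Z+2^{-j}A$ is the sum of an ample class and a positive multiple of a divisor whose base locus $S_j$ has codimension at least two. The sections of this divisor give a quasi-plurisubharmonic function $\varphi_j$ on $X$, smooth outside $S_j$ and tending to $-\infty$ along $S_j$, with $\theta+2^{-j}\omega+dd^c\varphi_j\geq0$. Let $(K_j)$ be an exhaustion of $U$ by compact sets. After subtracting a constant, we may assume $\varphi_j<\ell-1$ on $K_j$. Define
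\[
T_j=\theta+2^{-j}\omega+dd^c\rmax(\varphi_j,\ell).
\]
This is a closed positive current on $X$. It is smooth on $U$, and it equals $2^{-j}\omega$ on $K_j$. It is also smooth near a general point of each $D_i$, so it puts no mass on $D$. Hence
\[
\int_UT_j\wedge\omega^{n-1}=(Z+2^{-j}A)\cdot A^{n-1}\geq Z\cdot A^{n-1}>0.
\]
It follows that $T=\sum_jT_j|_U$ is a smooth closed semipositive form of infinite mass.

Finally, $U$ has a complete K\"ahler form $\omega_c$ by a theorem of Grauert \cite{Gra56}. The K\"ahler form $\omega_c+\omega+T$ is complete, and its top power is at least $nT\wedge\omega^{n-1}$.
\end{proof}

\begin{proposition}\label{prop:hypersurface}
If $D$ is not exceptional, then $U$ contains a closed analytic hypersurface which is not algebraic.
\end{proposition}

\begin{proof}
By Section \ref{sec:exceptional}, there is a very ample divisor $A'$ for which $h^0(X,A'+kD)$ is unbounded. The Fr\'echet space of holomorphic sections of $A'$ on $U$ is then infinite dimensional. By Baire's theorem it is not the union of the finite dimensional subspaces $H^0(X,A'+kD)$, so it contains a section $f$ which is not algebraic.

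Let $s$ be a non-zero section of $A'$ on $X$. Suppose that $\{f=0\}$ and $\{f=s\}$ are both algebraic. Then $f/s$ is a holomorphic map from a non-empty Zariski open subset of $X$ to $\PP^1\setminus\{0,1,\infty\}$. Such a map is algebraic by the big Picard theorem \cite[Section 6.3]{Kob}, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume (i), and let $T$ be a closed positive $(1,1)$-current on $U$. Take $\pi\colon Y\to X$ as in Proposition \ref{prop:model}. Pulling back local potentials defines a closed positive current $\pi^*T$ on $Y\setminus E$ with $\pi_*\pi^*T=T$. By Proposition \ref{prop:mass},
\[
\int_UT\wedge\omega^{n-1}=\int_{Y\setminus E}\pi^*T\wedge\pi^*\omega^{n-1}<\infty.
\]
So (i) implies (ii). Lemma \ref{lem:finite} shows that (ii) implies (iii), which contains (iv), and (iv) implies (i) by Proposition \ref{prop:infinite}.

If (ii) holds, every closed analytic hypersurface of $U$ has finite volume with respect to $\omega$. Its closure in $X$ is then analytic by Bishop's theorem \cite{Bishop}, hence algebraic by Chow's theorem. This gives (v), and (v) implies (i) by Proposition \ref{prop:hypersurface}.
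\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
A complete non-compact Riemannian manifold of non-negative Ricci curvature has infinite volume, by a theorem of Calabi and Yau \cite{Yau76}. By Theorem \ref{thm:A}, $D$ is not exceptional. If $D$ is irreducible, this says that its class is movable. That class is then a limit of classes of effective $\RR$-divisors whose support does not contain $D$, so its restriction to $D$ is pseudoeffective.
\end{proof}

\begin{remark}
Condition (iii) depends only on the complex manifold $U$. So having exceptional boundary is a biholomorphic invariant, although Serre's example shows that the Iitaka dimension of the boundary is not.
\end{remark}

\begin{remark}
If $U$ is Stein, it carries an unbounded holomorphic function, and the preimage of a suitable discrete subset of $\CC$ is a closed hypersurface with infinitely many components. Thus (v) fails, and an irreducible divisor with Stein complement has movable class. The positivity of hypersurfaces with Stein complement was studied by H\"oring and Peternell \cite{HP}.
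\end{remark}

\section{Two anticanonical examples}\label{sec:examples}

\subsection{General results}

From now on $D$ is smooth, connected and anticanonical, with normal bundle $N_D$. In the simplest case, our obstruction is exactly complementary to the known existence theorems.

\begin{corollary}\label{cor:picard}
Suppose that $\Pic(D)\cong\ZZ$, and let $N_D$ be $d$ times the ample generator. Then $U$ has a complete Ricci-flat K\"ahler metric if and only if $d\geq0$.
\end{corollary}

\begin{proof}
If $d<0$, there is no such metric by Theorem \ref{thm:B}. If $d=0$, we use \cite[Theorem D]{HHN}, which provides one on the complement of a smooth anticanonical divisor with holomorphically trivial normal bundle.

If $d>0$, we use the theorem of Tian and Yau \cite{TY90}, which has two hypotheses on the smooth anticanonical divisor $D$. It must be \emph{almost ample}: a multiple of $D$ defines a morphism which is an embedding near $D$. This follows from the ampleness of $N_D$ \cite[Theorem III.4.2]{Hart}. It must also be \emph{neat}: no compact curve in $U$ is homologous to a linear combination of curves in $D$. Such a combination would have degree zero against $N_D$. As $\Pic(D)\cong\ZZ$, it would then have degree zero against an ample divisor on $X$, which is impossible.
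\end{proof}

Both of our examples are obtained in the same way. Let $D'$ be a smooth anticanonical divisor in a projective manifold $X'$, and let $X$ be the blow-up of $X'$ along a smooth divisor $\Sigma\subset D'$. The strict transform $D\cong D'$ is anticanonical in $X$, and
\begin{equation}\label{eq:normal}
N_D\cong N_{D'}(-\Sigma).
\end{equation}

\subsection{A boundary with negative normal bundle}

Let $n\geq3$, let $D'\subset\PP^n$ be a general hypersurface of degree $n+1$, and let $\Sigma$ be its intersection with a general hypersurface of degree $n+2$. The resulting pair $(X,D)$ is the one considered by Guenancia, who shows that $X\setminus D$ is simply connected \cite[Proposition 3.1]{Gue}.

\begin{theorem}\label{thm:negative}
The manifold $X\setminus D$ has no complete K\"ahler metric of non-negative Ricci curvature. In particular, it has no complete Calabi--Yau metric.
\end{theorem}

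\begin{proof}
By \eqref{eq:normal} we have $N_D\cong\cO_{D'}(-1)$, which is not pseudoeffective. Apply Theorem \ref{thm:B}.
\end{proof}

\subsection{A boundary which cannot be contracted}

Let $X'\subset\PP^2\times\PP^2$ be a smooth divisor of bidegree $(1,1)$, and let $D'\subset X'$ be a very general anticanonical divisor, so that $D'$ has bidegree $(2,2)$. By \cite{Weh}, $D'$ is a K3 surface whose Picard group is generated by the two hyperplane classes $h_1,h_2$, with $h_1^2=h_2^2=2$ and $h_1\cdot h_2=4$. Let $\Sigma$ be a smooth curve in $|h_1+3h_2|$, and form $(X,D)$ as above.

\begin{theorem}\label{thm:wehler}
No bimeromorphic morphism from $X$ contracts $D$. Nevertheless, every closed positive $(1,1)$-current on $X\setminus D$ extends to $X$, and $X\setminus D$ has no complete K\"ahler metric of non-negative Ricci curvature.
\end{theorem}

\begin{proof}
By \eqref{eq:normal}, the normal bundle has class $h_1-h_2$. This class is non-zero and has degree zero against the ample class $h_1+h_2$, so neither $N_D$ nor its dual is pseudoeffective. In particular the class of $D$ is not movable, so $D$ is exceptional, and the last two assertions follow from Theorems \ref{thm:A} and \ref{thm:B}.

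The form $2x^2+8xy+2y^2$ has no non-trivial integral zero, so $D$ admits no morphism onto a curve. Suppose that $D$ is contracted to a point. The pullback of a non-zero local function vanishing at this point vanishes along $D$ to some finite order $k\geq1$. Its leading term is a non-zero section of $N_D^{-k}$, which is impossible.
\end{proof}

\end{document}
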